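\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sf}{\mathcal{S}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\ev}[1]{\langle #1\rangle}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{The Two-Dimensional Lieb-Schultz-Mattis Theorem Without Parity Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider translation-invariant, finite-range spin Hamiltonians on a two-dimensional torus that conserve a local charge and have a unique gapped ground state. Flux insertion shows that the charge per row and per column is an integer, which says nothing about a half-filled system when both sides of the torus are even. We prove that the charge per site is an integer on every sufficiently large torus of polynomially bounded aspect ratio. In particular, a rotation-invariant magnet with half-odd-integer spin per unit cell cannot have a unique gapped ground state on a large even-by-even torus. We insert flux quasi-adiabatically through only part of the torus and use a recent bound on mutual information to show that the two ends of the resulting string can be translated independently. Comparing crystal momenta then fixes the filling. Finally, we extend the result to a magnetic field, where it becomes the Diophantine relation between filling, flux and Hall conductance.
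\end{abstract}
\maketitle

A translation-invariant lattice system with a fractional charge per unit cell is expected never to have a unique gapped ground state. For chains this is the theorem of Lieb, Schultz and Mattis and its extensions \cite{lsm,al,oya}. In higher dimensions Oshikawa gave a flux insertion argument \cite{oshikawa}, and Hastings obtained a theorem by means of quasi-adiabatic continuation \cite{hast-lsm}; see also \cite{ns-lsm,bbdf}. These results constrain the charge in a cross-section of the torus. At half filling they therefore need one side of the torus to be odd, and they are silent about the even-by-even tori on which antiferromagnets are usually studied. Yao and Oshikawa, who describe the restriction as artificial, avoid it by tilting the boundary conditions \cite{yo}. This changes the Hamiltonian, and their argument also assumes that the gap survives flux insertion. In this paper we remove the restriction in two dimensions, for ordinary periodic boundary conditions.

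We first fix the setting. Let $\Lambda=\Z_{L_1}\times\Z_{L_2}$, with the sup distance. Each site $s=(x,y)$ carries a space $\mathbb{C}^d$ and a copy $q_s$ of a fixed Hermitian matrix with integer eigenvalues and norm at most $q_{\max}$. A unit cell with several spins counts as one site. We write $Q_X=\sum_{s\in X}q_s$ and $Q=Q_\Lambda$, and we call an operator \emph{neutral} if it commutes with $Q$. The unitaries $T_x,T_y$ translate by $e_1=(1,0)$ and $e_2=(0,1)$. The Hamiltonian $H=\sum_s h_s$ satisfies the following assumptions:
\begin{enumerate}
\item Each $h_s$ is Hermitian, is supported within distance $R$ of $s$, and has norm at most $J$.
\item Each $h_s$ is neutral.
\item $T_xh_sT_x^\dagger=h_{s+e_1}$ and $T_yh_sT_y^\dagger=h_{s+e_2}$.
\item $H$ has a unique normalized ground state $\Psi_0$, with energy $E_0$, and a spectral gap of at least $\gamma>0$.
\end{enumerate}
We write $\ev{\cdot}$ for the expectation in $\Psi_0$. By uniqueness, $\Psi_0$ is an eigenvector of $Q$, $T_x$ and $T_y$, so the filling
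\[
\nu=\ev{q_s}=\frac{\ev{Q}}{L_1L_2}
\]
is an integer multiple of $1/(L_1L_2)$.

Our main result is the following.
\begin{theorem}\label{thm:main}
For all $d,q_{\max},R,J,\gamma$ and $p\ge1$ there is an $L_0$ with the following property. If $L_0\le L_2\le L_1\le L_2^{\,p}$ and $H$ satisfies the assumptions above, then $\nu$ is an integer.
\end{theorem}

The earlier theorems give $\nu L_1\in\Z$ and $\nu L_2\in\Z$. On an $L\times L$ torus, Theorem~\ref{thm:main} thus improves $\nu\in\Z/L$ to $\nu\in\Z$.

\begin{cor}\label{cor:spin}
Consider a translation-invariant, $SU(2)$-invariant, finite-range interaction with half-odd-integer total spin per unit cell. Along every sequence of tori with $L_2\to\infty$ and $L_2\le L_1\le L_2^{\,p}$, the difference between the two lowest eigenvalues, counted with multiplicity, tends to zero. In particular this holds for $L\times L$ tori with $L$ even.
\end{cor}

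The hypotheses concern a single Hamiltonian on a single torus. We assume no gap for other sizes, for subregions or for twisted boundary conditions, and we do not assume that $\Psi_0$ is short-range entangled. Apart from standard tools, the proof uses one external result, stated as Theorem~\ref{thm:collar}. It is a bound on mutual information from OpenAI's recent preprint on the two-dimensional area law \cite{area}. For $L_1\ge L_2^5$, the Appendix replaces it by the one-dimensional area law.

\subsection*{Sketch of the main argument.}

We begin with the usual argument. One builds a unitary $U$ that threads a flux quantum through the vertical cycle of the torus. The idea we take from Hastings and Michalakis \cite{hm}, who build on \cite{hast-lsm}, is that $U$ can be controlled without any gap at nonzero flux. A small patch of the torus cannot distinguish the flux from a gauge transformation, so its quasi-adiabatic evolution is governed by the gapped Hamiltonian at zero flux. It follows that $U\Psi_0$ is close to $\Psi_0$ up to a phase. Since $U$ changes the vertical momentum by $2\pi\nu L_1$, the number $\nu L_1$ is an integer.

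Our proof has four steps. First, we thread the flux through only $m$ consecutive columns. The resulting state $\chi_m$ can be pictured as a string with two ends, and its momentum changes by $2\pi\nu$ when $m$ increases by one (Lemma~\ref{lem:g}). Second, we show that $\chi_m$ is produced from $\Psi_0$ by a unitary $V$ acting only near the two ends (Lemma~\ref{lem:ends}). Third, we translate the right-hand tensor factor of $V$ by one column, keep the left-hand factor in place, and show that the new unitary produces $\chi_{m+1}$ (Lemma~\ref{lem:move}). Fourth, we show that this operation does not change the momentum (Lemma~\ref{lem:mom}). The first and fourth steps are compatible only if $\nu$ is an integer.

In the language of topological phases, an end of the string is the anyon bound to a flux quantum, on which the two translations commute only up to $e^{2\pi i\nu}$ \cite{pv,cheng}. We assume no anyon theory. The use of statistical independence to localize a symmetry goes back to Doplicher and Longo \cite{dl}, and the related split property underlies the one-dimensional theorems of \cite{ott}.

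Throughout, $L=L_2$ is taken sufficiently large, and the constants $C,c>0$ depend only on $d,q_{\max},R,J,\gamma,p$. We write $a\approx b$ if $\|a-b\|\le C_kL^{-k}$ for every $k$, where $C_k$ depends only on $k$ and these parameters. For density matrices the norm is the trace norm. For unit vectors, $\psi\simeq\psi'$ means that $\psi\approx\lambda\psi'$ for some phase $\lambda$. Since $|\Lambda|\le L^{p+1}$, errors of this size remain of this size after summing over sites, multiplying by a power of $L$, or taking a square root.

After the proof we treat systems in a magnetic field (Theorem~\ref{thm:mag}) and list what remains open.

\section{Decoupling distant bands}

We identify a set of columns with the set of its sites. A \emph{band} is a set of consecutive columns, and $[a,b)$ is the band of columns $a,\dots,b-1$. For a set of columns $X$, let $X^{+r}$ be the set of columns within distance $r$ of $X$. We put
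\[
w=\lfloor L_1/100\rfloor,\qquad n=\lfloor L_1/2\rfloor,\qquad N_a=\{a\}^{+w}.
\]
The reduced density matrix of a vector $\psi$ on $X$ is $\psi|_X$, and $\rho_X=\Psi_0|_X$.

The following is a special case of the propositions ``A sublinear collar bound'' and ``Amplification'' in Sections 9 and 10 of \cite{area}. It is obtained by taking the trivial cut and a template consisting of one rectangle; the two statements are restated and combined in Section 3.1 of \cite{peps}. We write $\mathsf{I}$ for the mutual information.

\begin{theorem}[\cite{area}]\label{thm:collar}
Fix a local dimension, an interaction range, a bound on the norms of the interaction terms, a gap $\gamma>0$ and an integer $k$. There are $\eta<1$ and $C',u_0<\infty$ with the following property. Let $\Sigma\subset\Z^2$ be a finite rectangle, and consider a Hamiltonian on $\Sigma$ with these parameters, one term for each support, a unique ground state and a gap of at least $\gamma$. If $u\ge u_0$, if $T\subset\Sigma$ is a rectangle with sides at most $u$, and if $T'\subset\Sigma$ is at distance more than $u^\eta$ from $T$, then $\mathsf{I}(T:T')\le C'u^{-k}$ in the ground state.
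\end{theorem}

\begin{prop}[Decoupling]\label{prop:split}
If two bands $A,A'$ are at distance at least $w$, then $\rho_{A\cup A'}\approx\rho_A\otimes\rho_{A'}$.
\end{prop}
\begin{proof}
Let $|x|$ and $|y|$ denote distances from $0$ on the two circles. Choose the origin and $r$ so that $A\subset\{|x|\le r\}\subset A^{+1}$. Fold the torus onto a rectangle $\Sigma$ by $(x,y)\mapsto(|x|,|y|)$. At most four sites land on each point. Where there are fewer, add uncoupled spins with a unique ground state and gap $\gamma$. Folding does not increase distances, so after merging terms with the same support we obtain a Hamiltonian as in Theorem~\ref{thm:collar}, with local dimension $d^4$ and parameters independent of the size.

Take $T=\{|x|\le r\}$, $T'=\{|x|\ge r+w-1\}$ and $u=L_1$. Then $A\subset T$ and $A'\subset T'$, and $w-1>u^\eta$ for large $L$. Monotonicity of the mutual information gives $\mathsf{I}(A:A')\approx0$, and Pinsker's inequality completes the proof.
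\end{proof}

We also use two standard facts about unit vectors. By Uhlmann's theorem \cite{uhlmann},
\be\label{uhlmann}
\psi|_X\approx\psi'|_X\quad\Longrightarrow\quad V\psi\approx\psi'\ \text{ for some unitary $V$ supported on $\Lambda\setminus X$}.
\ee
By assumption 4,
\be\label{variational}
\ev{\psi,H\psi}\approx E_0\quad\Longrightarrow\quad\psi\simeq\Psi_0 .
\ee

\section{The quasi-adiabatic evolution}

\subsection{The filter}

We use the exact form of quasi-adiabatic continuation \cite{hast-dis,bmns}. Fix a real, even Schwartz function $f$ with $\int f=1$ whose Fourier transform is supported in $(-\gamma,\gamma)$, and set
\[
\Sf(O)=-\int_{-\infty}^{\infty}f(t)\int_0^te^{iuH}Oe^{-iuH}\,du\,dt .
\]
Let $\Pi$ project onto the orthogonal complement of $\Psi_0$. Taking matrix elements in an eigenbasis of $H$ gives
\be\label{filter}
\Sf(O)\Psi_0=-i(H-E_0)^{-1}\Pi\,O\Psi_0,\qquad\text{and hence}\qquad \Sf(i[H,O])\Psi_0=(O-\ev{O})\Psi_0 .
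\ee

Let $\ell=\lceil L^{1/3}\rceil$, and let $B_s$ be the ball of radius $\ell$ around $s$. Define $\Sf_s$ in the same way as $\Sf$, with $H$ replaced by the sum of the $h_{s'}$ with $s'$ within distance $\ell-R$ of $s$. Suppose $O$ is Hermitian, neutral, of norm at most $C$, and supported within distance $R$ of $s$. Then $\Sf_s(O)$ is Hermitian, neutral, of norm at most $C$, and supported in $B_s$. Moreover,
\be\label{trunc}
\Sf_s(O)\approx\Sf(O).
\ee
This follows from the Lieb-Robinson bound \cite{lr,nsy} for $|t|\le c\ell$ and from the decay of $f$ for larger $|t|$.

As in \cite{bbdf}, the filter lets us remove the fluctuations of the charge in a band. Define the current through the cut between columns $a-1$ and $a$, and its filtered version, by
\[
\Jc^x_a=\sum_s i[h_s,Q_{[a,a+n)}],\qquad D_a=\sum_s\Sf_s\big(i[h_s,Q_{[a,a+n)}]\big),
\]
where both sums run over the sites within distance $R$ of column $a$. The operator $D_a$ is supported within distance $\ell+R$ of column $a$, and $T_xD_aT_x^\dagger=D_{a+1}$. Suppose that $[a,b)$ and its complement both have at least $10w$ columns. Then $i[H,Q_{[a,b)}]=\Jc^x_a-\Jc^x_b$ by neutrality, so (\ref{filter}) and (\ref{trunc}) give
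\be\label{Qbar}
\bar Q_{[a,b)}\Psi_0\approx\nu L\,(b-a)\,\Psi_0,\qquad \bar Q_{[a,b)}=Q_{[a,b)}-D_a+D_b .
\ee

\subsection{Flux unitaries}

We spread the flux uniformly in the vertical direction, as in \cite{oshikawa}. Put $\beta=2\pi/L$. For $s=(x,y)$ let
\[
Y_s=\sum_{s'=(x',y')\in B_s}(y'-y)\,q_{s'},\qquad k_s=\Sf_s\big(i[h_s,Y_s]\big),\qquad k_s(\theta)=e^{-i\theta Y_s}k_se^{i\theta Y_s},
\]
where $y'-y$ is taken in $[-\ell,\ell]$. For a set of columns $I$ define $W_I(\theta)$, $0\le\theta\le\beta$, by
\be\label{WI}
\partial_\theta W_I(\theta)=-i\sum_{s:\,B_s\subset I}k_s(\theta)\,W_I(\theta),\qquad W_I(0)=1 .
\ee
The flux unitary on $I$ is
\[
U_I=e^{i\beta Y_I}\,W_I(\beta),\qquad Y_I=\sum_{(x,y)\in I}y\,q_{(x,y)},\qquad y\in\{0,\dots,L-1\}.
\]
We drop the subscript when $I=\Lambda$.

The unitary $U_I$ is supported on $I$ and commutes with $Q_I$. The generator in (\ref{WI}) commutes with $T_y$. Also, $T_yY_IT_y^\dagger$ equals $Y_I-Q_I$ plus $L$ times the charge of $I$ in row $0$, and this charge has integer spectrum. Therefore
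\be\label{covariance}
T_xU_IT_x^\dagger=U_{I+1},\qquad T_yU_IT_y^\dagger=e^{-i\beta Q_I}U_I .
\ee

\begin{lemma}[Locality]\label{lem:LR}
Let $G(\theta)$ and $G'(\theta)$, $0\le\theta\le\beta$, be the unitary evolutions generated by $\sum_sg_s(\theta)$ and $\sum_sg'_s(\theta)$, where $g_s,g_s'$ are Hermitian, supported in $B_s$, and of norm at most $C$. Let $\|Z\|\le1$, and suppose that $g_s=g'_s$ for all $s$ within distance $L/2000$ of the support of $Z$. Then, uniformly in $Z$ and $\theta$,
\[
G^\dagger ZG\approx G'^\dagger ZG',\qquad GZG^\dagger\approx G'ZG'^\dagger .
\]
\end{lemma}
\begin{proof}
By Duhamel's formula it suffices to bound the commutator of the evolved $Z$ with $g_s-g'_s$, for $s$ at distance more than $L/2000$ from the support of $Z$. The Lieb-Robinson iteration \cite{nsy} bounds this commutator by a sum over chains of overlapping balls that lead from the support of $Z$ to $B_s$. Such a chain has at least $cL/\ell$ members. There are at most $|\Lambda|$ choices for the first ball and at most $(4\ell+1)^2$ for each later one, and each member contributes a factor of at most $C\beta$. Since $\ell^2\beta\le CL^{-1/3}$, the sum is at most $C|\Lambda|(CL^{-1/3})^{cL/\ell}\approx0$.
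\end{proof}

The factor $e^{i\beta Y_I}$ is a product of single-site unitaries, and $w/4>L/2000+\ell$. Lemma~\ref{lem:LR} therefore has the following consequence. If $\|Z\|\le1$ and $Z$ is supported on a set of columns $X$, then
\be\label{local}
I\cap X^{+w/4}=I'\cap X^{+w/4}\quad\Longrightarrow\quad U_I^\dagger ZU_I\approx U_{I'}^\dagger ZU_{I'}\ \text{ and }\ U_IZU_I^\dagger\approx U_{I'}ZU_{I'}^\dagger .
\ee
In this case $(U_I\Psi_0)|_X\approx(U_{I'}\Psi_0)|_X$. Taking $I'=I\cap X^{+w/4}$ also shows that $U_I^\dagger ZU_I$ and $U_IZU_I^\dagger$ can be approximated by operators supported on $X^{+w/4}$.

\subsection{Energy estimate}

The next lemma is the virtual flux argument of \cite{hast-lsm,hm}, written in the uniform gauge.

\begin{lemma}\label{lem:flux}
Let $O$ be neutral and supported in $B_s$, with $\|O\|\le1$, and put $O(\theta)=e^{-i\theta Y_s}Oe^{i\theta Y_s}$. Then for $0\le\theta\le\beta$,
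\be\label{fluxlocal}
\ev{W(\theta)^\dagger O(\theta)W(\theta)}\approx\ev{O}.
\ee
Moreover, $U\Psi_0\simeq\Psi_0$.
\end{lemma}
\begin{proof}
Let $y_0$ be the row of $s$, and let $\xi(y)$ be the distance in $\Z_L$ from $y$ to $y_0-\lfloor L/4\rfloor$. The function $\xi$ is $1$-Lipschitz, and on the rows within $L/5$ of $y_0$ it increases with slope one. Put
\[
Q_\xi=\sum_{(x,y)}\xi(y)\,q_{(x,y)},\qquad K_\xi=\sum_{s'}k^\xi_{s'},\qquad k^\xi_{s'}=\Sf_{s'}\big(i[h_{s'},Q_\xi]\big).
\]
By neutrality, $[h_{s'},Q_\xi]$ depends only on the differences of $\xi$ across the support of $h_{s'}$, so $\|k^\xi_{s'}\|\le C$. By (\ref{filter}) and (\ref{trunc}),
\be\label{tent}
(Q_\xi-K_\xi)\Psi_0\approx\ev{Q_\xi}\Psi_0 .
\ee

The unitary $G(\theta)=e^{-i\theta Q_\xi}e^{i\theta(Q_\xi-K_\xi)}$ solves an equation of the form (\ref{WI}) with terms $e^{-i\theta Q_\xi}k^\xi_{s'}e^{i\theta Q_\xi}$. For $s'$ within $L/10$ of row $y_0$, neutrality shows that this term equals $k_{s'}(\theta)$. Similarly, $O(\theta)=e^{-i\theta Q_\xi}Oe^{i\theta Q_\xi}$. Lemma~\ref{lem:LR} gives
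\[
W(\theta)^\dagger O(\theta)W(\theta)\approx G(\theta)^\dagger O(\theta)G(\theta)=e^{-i\theta(Q_\xi-K_\xi)}\,O\,e^{i\theta(Q_\xi-K_\xi)},
\]
and (\ref{fluxlocal}) follows from (\ref{tent}).

On $B_s$, the coefficients of $Y$ and $Y_s$ differ by a constant modulo $L$. Since $O$ is neutral and $e^{i\beta Lq_{s'}}=1$, we have $e^{-i\beta Y}Oe^{i\beta Y}=O(\beta)$. Hence $\ev{U^\dagger h_sU}\approx\ev{h_s}$ for every $s$. Summing over $s$ and using (\ref{variational}) gives $U\Psi_0\simeq\Psi_0$.
\end{proof}

\section{Moving one end of the string}

For $m\in\{n,n+1\}$ define
\[
\chi_m=U_{[0,m)}\Psi_0 .
\]

\begin{lemma}[Localization of the ends]\label{lem:ends}
There is a unitary $V$ supported on $N_0\cup N_n$ such that $V\Psi_0\approx\chi_n$.
\end{lemma}
\begin{proof}
The complement of $N_0\cup N_n$ consists of a band $A$ inside $[0,n)$ and a band $A'$ outside it. Put $I=A^{+w/4}$, which is at distance more than $w$ from $A'$. By (\ref{local}), and then by Proposition~\ref{prop:split} for $I$ and $A'$,
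\[
\chi_n|_{A\cup A'}\approx(U_I\Psi_0)|_{A\cup A'}\approx(U_I\Psi_0)|_A\otimes\rho_{A'} .
\]
By (\ref{local}) and Lemma~\ref{lem:flux}, $(U_I\Psi_0)|_A\approx(U\Psi_0)|_A\approx\rho_A$. Therefore
\[
\chi_n|_{A\cup A'}\approx\rho_A\otimes\rho_{A'}\approx\rho_{A\cup A'},
\]
and (\ref{uhlmann}) provides $V$.
\end{proof}

We know nothing about the structure of $V$ inside the two windows, and we do not need it to be a product. For each band $X$, the translation $T_x$ induces a unitary $\mu$ from the Hilbert space of $X$ to that of $X+1$, and $\mu\rho_X\mu^\dagger=\rho_{X+1}$. Applying $\mu$ to the window $N_n$ alone, we define
\[
\hat V=(1\otimes\mu)\,V\,(1\otimes\mu)^\dagger .
\]
This is a unitary supported on $N_0\cup N_{n+1}$.

\begin{lemma}[Translation of one end]\label{lem:move}
$\hat V\Psi_0\simeq\chi_{n+1}$.
\end{lemma}
\begin{proof}
We first show that
\be\label{marginals}
(\hat V\Psi_0)|_X\approx\chi_{n+1}|_X
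\ee
for every band $X$ with at most $w$ columns. Put $P_a=N_a^{+w}$. Such a band lies in $P_0$, lies in $P_{n+1}$, or is disjoint from $N_0\cup N_{n+1}$. We treat the three cases in turn.

For the first case, Proposition~\ref{prop:split} and the identity $\mu\rho_{N_n}\mu^\dagger=\rho_{N_{n+1}}$ give
\[
(\hat V\Psi_0)|_{P_0}\approx\Tr_{N_{n+1}}\big[\hat V(\rho_{P_0}\otimes\rho_{N_{n+1}})\hat V^\dagger\big]
=\Tr_{N_n}\big[V(\rho_{P_0}\otimes\rho_{N_n})V^\dagger\big]\approx\chi_n|_{P_0}.
\]
By (\ref{local}), $\chi_n|_{P_0}\approx\chi_{n+1}|_{P_0}$.

For the second case, we find in the same way that
\[
(\hat V\Psi_0)|_{P_{n+1}}\approx\Tr_{N_0}\big[\hat V(\rho_{N_0}\otimes\rho_{P_{n+1}})\hat V^\dagger\big]
=\mu\,\Tr_{N_0}\big[V(\rho_{N_0}\otimes\rho_{P_n})V^\dagger\big]\,\mu^\dagger\approx(T_x\chi_n)|_{P_{n+1}}.
\]
By (\ref{covariance}), $T_x\chi_n$ equals $U_{[1,n+1)}\Psi_0$ up to a phase. By (\ref{local}), its marginal on $P_{n+1}$ is $\approx\chi_{n+1}|_{P_{n+1}}$.

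In the third case, $(\hat V\Psi_0)|_X=\rho_X$. The band $X^{+w/4}$ lies either outside $[0,n+1)$ or inside it. If it lies outside, then $\chi_{n+1}|_X=\rho_X$. If it lies inside, then $\chi_{n+1}|_X\approx(U\Psi_0)|_X\approx\rho_X$ by (\ref{local}) and Lemma~\ref{lem:flux}. This proves (\ref{marginals}).

Now let $I=[0,n+1)$ and $\psi=U_I^\dagger\hat V\Psi_0$. By (\ref{local}), each $U_Ih_sU_I^\dagger$ is approximated by an operator on a band with at most $w$ columns. Hence (\ref{marginals}) gives
\[
\ev{\psi,H\psi}=\sum_s\ev{\hat V\Psi_0,\,U_Ih_sU_I^\dagger\,\hat V\Psi_0}\approx\sum_s\ev{\chi_{n+1},\,U_Ih_sU_I^\dagger\,\chi_{n+1}}=E_0 .
\]
By (\ref{variational}), $\psi\simeq\Psi_0$, which is the claim.
\end{proof}

\section{Computing the momentum}

Let $T_y\Psi_0=t\Psi_0$. We measure the vertical momentum of a unit vector $\psi$, relative to the ground state, by
\[
\kappa(\psi)=t^{-1}\ev{\psi,T_y\psi}.
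\]
This does not depend on the phase of $\psi$. We compare $\kappa(\chi_{n+1})$ with $\kappa(\chi_n)$ in two ways.

\begin{lemma}\label{lem:g}
We have $|\kappa(\chi_n)|\ge1/2$ and $\kappa(\chi_{n+1})\approx e^{-2\pi i\nu}\kappa(\chi_n)$.
\end{lemma}
\begin{proof}
Let $I=[0,m)$ with $m\in\{n,n+1\}$. By (\ref{covariance}) and $[U_I,Q_I]=0$,
\[
\kappa(\chi_m)=\ev{e^{-i\beta Q_I}} .
\]
Only the $O(L)$ terms at the two boundaries of $I$ fail to commute with $Q_I$, so
\[
\gamma\Var(Q_I)\le\ev{Q_I(H-E_0)Q_I}=\tfrac12\ev{[Q_I,[H,Q_I]]}\le CL .
\]
Thus $|\kappa(\chi_m)|\ge1-\beta^2\Var(Q_I)/2\ge1/2$.

The operator $\bar Q_I$ is the sum of $Q_{I\cap N_0}-D_0$, of $Q_{I\cap N_m}+D_m$, and of the charge in the rest of $I$. These three terms have disjoint supports. Therefore $e^{-i\beta Q_I}=F\,F'_m\,e^{-i\beta\bar Q_I}$, where
\[
F=e^{-i\beta Q_{I\cap N_0}}\,e^{i\beta(Q_{I\cap N_0}-D_0)},\qquad F'_m=e^{-i\beta Q_{I\cap N_m}}\,e^{i\beta(Q_{I\cap N_m}+D_m)} .
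\]
By (\ref{Qbar}) and Proposition~\ref{prop:split},
\[
\kappa(\chi_m)\approx e^{-2\pi i\nu m}\ev{F}\ev{F'_m}.
\]
The unitary $F$ does not depend on $m$, and $F'_{n+1}=T_xF'_nT_x^\dagger$ has the same expectation as $F'_n$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:mom}
$\kappa(\chi_{n+1})\approx\kappa(\chi_n)$.
\end{lemma}
\begin{proof}
The translation $T_y$ is a tensor product over columns. Let $\tau$ and $\hat\tau$ be its factors on $N_0\cup N_n$ and on $N_0\cup N_{n+1}$. By Lemmas~\ref{lem:ends} and \ref{lem:move} and Proposition~\ref{prop:split},
\begin{align}
\kappa(\chi_n)&\approx\ev{V^\dagger T_yVT_y^\dagger}\approx\Tr\big[(\rho_{N_0}\otimes\rho_{N_n})\,V^\dagger\tau V\tau^\dagger\big],\nonumber\\
\kappa(\chi_{n+1})&\approx\ev{\hat V^\dagger T_y\hat VT_y^\dagger}\approx\Tr\big[(\rho_{N_0}\otimes\rho_{N_{n+1}})\,\hat V^\dagger\hat\tau\hat V\hat\tau^\dagger\big].\label{momhat}
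\end{align}
Conjugation by $1\otimes\mu$ carries $\rho_{N_0}\otimes\rho_{N_n}$, $V$ and $\tau$ to $\rho_{N_0}\otimes\rho_{N_{n+1}}$, $\hat V$ and $\hat\tau$. The two traces are therefore equal.
\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:g} and \ref{lem:mom} give $e^{2\pi i\nu}\approx1$. If $\nu$ is not an integer, its distance from $\Z$ is at least $1/(L_1L_2)\ge L^{-p-1}$. This is impossible once $L$ exceeds a constant $L_0$ that depends only on $d,q_{\max},R,J,\gamma,p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spin}]
Suppose that the difference is at least $\gamma>0$ along a subsequence. Let $S^z_s$ be the $z$-component of the total spin of cell $s$. Its eigenvalues are half-odd integers, so $q_s=S^z_s+1/2$ has integer spectrum. A unique ground state is a singlet, so $\nu=1/2$. This contradicts Theorem~\ref{thm:main}.
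\end{proof}

\section{Discussion and extensions}

\subsection{Magnetic translations}

Let $0\le\phi<1$, with $\phi L_1$ and $\phi L_2$ integers. A system with $\phi$ flux quanta per plaquette satisfies assumption 3 with $T_x$ replaced by the magnetic translation
\[
M=T_x\,e^{-2\pi i\phi Y}.
\]
For free fermions, the filling and the Hall conductance $\sigma$ then obey $\nu-\sigma\phi\in\Z$ \cite{daz}. Many-body versions of this relation were obtained in \cite{lro,misw,bbdf}. Flux insertion through the whole torus constrains only the charge in a full row or column. On the present tori, where both magnetic translations are symmetries, $\sigma\phi L_1$ and $\sigma\phi L_2$ are already integers, so that constraint does not involve $\sigma$.

We define $\sigma$ by the Kubo formula, as in \cite{hm}. Let $\Jc^y_b$ be the current through the cut between rows $b-1$ and $b$, defined in the same way as $\Jc^x_a$. Twisting the boundary conditions along one vertical and one horizontal cut gives a family of Hamiltonians with $\partial_{\theta_x}H=-\Jc^x_a$ and $\partial_{\theta_y}H=-\Jc^y_b$ at zero twist. In units of $e^2/h$,
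\[
\sigma=4\pi\Im\ev{\partial_{\theta_y}\Psi_0,\partial_{\theta_x}\Psi_0}\big|_{\theta_x=\theta_y=0}.
\]
First-order perturbation theory and (\ref{filter}) give $\Pi\,\partial_{\theta_x}\Psi_0=i\Sf(\Jc^x_a)\Psi_0$, and similarly for $\theta_y$. Hence
\be\label{kubo}
\sigma=-2\pi i\,\ev{[\Sf(\Jc^y_b),\Sf(\Jc^x_a)]},
\ee
which by symmetry does not depend on $a$ or $b$.

\begin{theorem}\label{thm:mag}
Under the hypotheses of Theorem~\ref{thm:main}, with $T_x$ replaced by $M$ and with $L_0$ independent of $\phi$, there is an integer $N$ such that $\sigma\approx N$ and
\[
\nu-N\phi\in\Z .
\]
\end{theorem}

For example, at half filling and with flux $\pi$ per plaquette, a unique gapped ground state has odd Hall conductance. The statement $\sigma\approx N$ is the theorem of \cite{hm}; the new part is the relation with $\nu$.

Before Lemma~\ref{lem:mom} we used only three properties of $T_x$: it sends $h_s$ to $h_{s+e_1}$, it sends $q_s$ to $q_{s+e_1}$, and it maps each column unitarily to the next. All three hold for $M$. Lemmas~\ref{lem:LR}--\ref{lem:g} therefore remain valid, with $\mu$ now induced by $M$. To modify Lemma~\ref{lem:mom}, we need the charge at one end of the string. The computation follows the index argument of \cite{bbdf}.

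\begin{lemma}[Charge of an end]\label{lem:charge}
Let $V_\alpha=e^{i\alpha Q_{N_n}}Ve^{-i\alpha Q_{N_n}}$. For $0\le\alpha\le2\pi$ we have $V_\alpha\Psi_0\approx e^{-i\alpha\sigma}V\Psi_0$.
\end{lemma}
\begin{proof}
Let $X=[a,b)$ with $a=25w$ and $b=75w$. This band contains $N_n$ and is disjoint from $N_0$. Put $K_a(\theta)=\sum_{s\in N_a}k_s(\theta)$ and
\[
\Gamma_a=\int_0^\beta W(\theta)^\dagger\, i[K_a(\theta),Q_X]\,W(\theta)\,d\theta-\big(U^\dagger D_aU-D_a\big).
\]
Define $\Gamma_b$ in the same way, with the opposite sign in front of the last term. Differentiating $W(\theta)^\dagger Q_XW(\theta)$ gives
\[
U^\dagger\bar Q_XU-\bar Q_X=\Gamma_a+\Gamma_b .
\]
For $U_{[0,n)}$ the contribution of the cut at $b$ is absent, and near $a$ Lemma~\ref{lem:LR} applies. Thus
\be\label{pump}
U_{[0,n)}^\dagger\bar Q_XU_{[0,n)}-\bar Q_X\approx\Gamma_a .
\ee

By (\ref{Qbar}) and Lemma~\ref{lem:flux}, $(\Gamma_a+\Gamma_b)\Psi_0\approx0$. By Lemma~\ref{lem:LR}, $\Gamma_a$ and $\Gamma_b$ are approximated by Hermitian operators on $N_a^{+w}$ and $N_b^{+w}$, with norms bounded by a power of $L$. Proposition~\ref{prop:split} then gives $\Var(\Gamma_a)+\Var(\Gamma_b)\approx0$, so
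\[
\Gamma_a\Psi_0\approx\ev{\Gamma_a}\Psi_0 .
\]

We next evaluate $\ev{\Gamma_a}$. The term involving $D_a$ has expectation $\approx0$, since $U\Psi_0\simeq\Psi_0$. Applying (\ref{fluxlocal}) to each $i[k_s,Q_X]$, and then using $\ev{[K_a(0),\bar Q_X]}\approx0$, we obtain
\[
\ev{\Gamma_a}\approx\beta\ev{i[K_a(0),Q_X]}\approx\beta\ev{i[K_a(0),D_a]}=\beta\sum_{s\in\Lambda}\ev{i[k_s,D_a]} .
\]
Writing a linear function as a sum of step functions shows that $\sum_si[h_s,Y_s]=\sum_{y}\Jc^y_y$, where $y$ runs over the $L$ rows. By (\ref{trunc}) and (\ref{kubo}),
\[
\ev{\Gamma_a}\approx\beta\sum_{y}\ev{i[\Sf(\Jc^y_y),\Sf(\Jc^x_a)]}=-\sigma .
\]

Equations (\ref{Qbar}) and (\ref{pump}) now give $\bar Q_X\chi_n\approx(\ev{Q_X}-\sigma)\chi_n$. Since $\bar Q_X-Q_{N_n}$ is supported outside $N_0\cup N_n$, we have $V_\alpha=e^{i\alpha\bar Q_X}Ve^{-i\alpha\bar Q_X}$. Applying this to $\Psi_0$ and using $V\Psi_0\approx\chi_n$ proves the lemma.
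\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mag}]
Since $V_{2\pi}=V$, Lemma~\ref{lem:charge} gives $\sigma\approx N$ for an integer $N$. The computation leading to (\ref{covariance}), together with $\phi L\in\Z$, gives
\[
(1\otimes\mu)^\dagger\,\hat\tau\,(1\otimes\mu)=\tau\,e^{2\pi i\phi Q_{N_n}} .
\]
Equation (\ref{momhat}) therefore becomes
\[
\kappa(\chi_{n+1})\approx\Tr\big[(\rho_{N_0}\otimes\rho_{N_n})\,V^\dagger\tau V_{2\pi\phi}\tau^\dagger\big]\approx t^{-1}\ev{V\Psi_0,T_yV_{2\pi\phi}\Psi_0}\approx e^{-2\pi i\phi N}\kappa(\chi_n).
\]
Comparing with Lemma~\ref{lem:g}, we get $e^{2\pi i(\nu-N\phi)}\approx1$. The number $\nu-N\phi$ is a multiple of $1/(L_1L_2)$, so it is an integer for large $L$.
\end{proof}

\subsection{What remains open}

Corollary~\ref{cor:spin} gives no rate, because we have not tracked how the constants in Theorem~\ref{thm:collar} depend on $\gamma$. When one side is odd, the gap is known to be $O(\log L/L)$ \cite{hast-lsm,ns-lsm}, and we do not know whether this also holds when both are even.

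At filling $\nu=r/r'$ in lowest terms, one expects the ground state degeneracy of a gapped system to be a multiple of $r'$ on every large torus. We have excluded only a unique ground state, since Theorem~\ref{thm:collar} assumes uniqueness. For similar reasons we have not treated fermions or three dimensions.

We used the upper bound on $L_1$ to sum local errors, and we expect that some such bound is necessary. Heuristically, the topological sectors of a spin liquid on a cylinder of even circumference can have energy densities that differ by an exponentially small amount. An exponentially long torus could then have a unique ground state and a gap of order one.

\appendix
\section{Decoupling on long tori}

Here we prove Proposition~\ref{prop:split} for $L^5\le L_1\le L^p$ without using Theorem~\ref{thm:collar}. The only input is the following result of Arad, Kitaev, Landau and Vazirani \cite{aklv}. For an open chain with local dimension $D$, nearest-neighbor terms of norm at most one, a unique ground state and gap $\epsilon\le1$, the entanglement entropy across any cut is $O(\epsilon^{-1}\log^3D)$. A related use of Gaussian filtering to reduce mutual information appears in \cite{peps}.

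Choose a band $X$ with an odd number of columns that contains $A$, is disjoint from $A'$, and has its boundary at distance at least $w/3$ from both. Fold the ring of columns about the center of $X$. Group the folded columns into blocks of bounded width at least $2R+1$, so that $X$ is a union of blocks. This gives a nearest-neighbor chain with $\log D\le CL$ and terms of norm at most $CL$. After rescaling, the cited result shows that the entropy of $\rho_X$ is at most $CL^4$.

Now take two copies of the system, and let $\mathsf{X}$ exchange the copies on $X$. Put
\[
\Phi=\Psi_0\otimes\Psi_0,\qquad \Phi'=\mathsf{X}\Phi,\qquad \mathsf{H}=H\otimes1+1\otimes H,\qquad \mathsf{H}'=\mathsf{X}\mathsf{H}\mathsf{X}.
\]
The vectors $\Phi$ and $\Phi'$ are the unique ground states of $\mathsf{H}$ and $\mathsf{H}'$, with gap at least $\gamma$. The two Hamiltonians differ only in the terms that cross the boundary of $X$. The second R\'enyi entropy is at most the von Neumann entropy, so
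\[
\ev{\Phi,\Phi'}=\Tr\rho_X^2\ge e^{-CL^4}.
\]

Let $Z$ be Hermitian, with $\|Z\|\le1$, and supported on $A\cup A'$ in the first copy. Its expectations in $\Phi$ and $\Phi'$ are $z=\Tr(\rho_{A\cup A'}Z)$ and $z'=\Tr((\rho_A\otimes\rho_{A'})Z)$. Let $\bar Z$ and $\bar Z'$ be the averages of $e^{it\mathsf{H}}Ze^{-it\mathsf{H}}$ and $e^{it\mathsf{H}'}Ze^{-it\mathsf{H}'}$ over a centered Gaussian in $t$ with variance $w$. The gap gives
\[
\|\bar Z\Phi-z\Phi\|\le e^{-\gamma^2w/2},\qquad\|\bar Z'\Phi'-z'\Phi'\|\le e^{-\gamma^2w/2}.
\]
The Lieb-Robinson bound for $|t|\le cw$, together with the Gaussian tail for larger $|t|$, gives $\|\bar Z-\bar Z'\|\le C|\Lambda|^2e^{-cw}$. Evaluating $\ev{\Phi,(\bar Z-\bar Z')\Phi'}$, we find
\[
|z-z'|\,\ev{\Phi,\Phi'}\le C|\Lambda|^2e^{-cw}.
\]
Since $w\ge L^5/101$, it follows that $z\approx z'$ uniformly in $Z$, which proves the proposition.

\end{document}
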